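\documentclass[12pt]{amsart}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}

\title[Hardy--Sobolev--Maz'ya inequality on nonamenable groups]
{The optimal exponent in the Hardy--Sobolev--Maz'ya inequality on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy--Sobolev--Maz'ya inequality, optimal exponent, nonamenable group,
Green function, spectral radius, branching random walk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\sloppy

\begin{abstract}
For every irreducible symmetric random walk on a nonamenable group, the Green
function at the spectral radius is shown to lie in weak $\ell^2$. It follows
that the spectral gap inequality, with its best constant, admits an $\ell^4$
Sobolev remainder. We construct Cayley graphs showing that no smaller exponent
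works in general. We also obtain the critical Poincar\'e--Sobolev inequality on
all nonamenable normal coverings of closed four-manifolds.
\end{abstract}
\maketitle

\section{Main results and discussion}

Let $p$ be a symmetric Markov kernel on a countable set $X$, invariant under a
transitive group of permutations of $X$, and let
\[
\mathcal{E}(u)=\frac12\sum_{x,y\in X}p(x,y)(u(x)-u(y))^2,\quad u\in\ell^2(X).
\]
Examples are the simple random walk on a transitive graph and any symmetric
random walk on a group, with arbitrarily long jumps. If $\rho$ is the norm of
the transition operator on $\ell^2(X)$, then $\lambda=1-\rho$ is the best
constant in
\begin{equation}\label{gap}
\mathcal{E}(u)\geq\lambda\|u\|_2^2 .
\end{equation}
We assume that $\lambda>0$. For an irreducible walk on a group this means that
the group is nonamenable \cite{Kesten}.

On the hyperbolic space, the analogue of (\ref{gap}) can be improved without
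lowering its constant. For $n\geq3$ and $2<q\leq 2^*=2n/(n-2)$,
\begin{equation}\label{hyperbolic}
\int_{\mathbb{H}^n}|\nabla u|^2\geq\frac{(n-1)^2}{4}\|u\|_2^2+c\|u\|_q^2,
\quad u\in C_c^\infty(\mathbb{H}^n),
\end{equation}
see \cite{ManciniSandeep}. The case $q=2^*$ is the Hardy--Sobolev--Maz'ya
inequality on a half-space \cite{Mazya}, written in a conformal metric. How much
of (\ref{hyperbolic}) is due to nonamenability alone? That is, for which $q$
does every kernel $p$ as above satisfy
\begin{equation}\label{HSM}
\mathcal{E}(u)\geq\lambda\|u\|_2^2+c\|u\|_q^2,\quad u\in\ell^2(X),
\end{equation}
with some $c=c(p,q)>0$?

By duality, this is a question about the Green function at the spectral radius,
\begin{equation}\label{Green}
G(x,y)=\sum_{n\geq1}\rho^{-n}p_n(x,y),
\end{equation}
where $p_n$ is the $n$-step kernel. Guivarc'h's theorem that $G$ is finite
(\cite{Guivarch}, \cite[Theorem 7.8]{Woess}) amounts to (\ref{HSM}) with
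$q=\infty$. In negative curvature $G$ is known to obey a square-root law. The
sums or integrals of $G^2$ over spheres are bounded on universal coverings of
closed negatively curved manifolds \cite{Hamenstadt}, and for finitely supported
symmetric walks on Fuchsian and hyperbolic groups \cite{GouezelLalley,Gouezel}.
Further, let $\omega(r)$ be the exponential growth rate of the sums of
$\sum_nr^np_n(e,\cdot)$ over spheres, and let $v$ be that of the volume. The
inequality $\omega(1/\rho)\leq v/2$, which limits the size of a transient
branching random walk, has been proved for free, hyperbolic and relatively
hyperbolic groups \cite{HueterLalley,SWX,DWY1}. On a general group
$\omega(r)\leq v/2$ is immediate for $r<1/\rho$, but the continuity of $\omega$
at $1/\rho$ is singled out in \cite[Section 2.2]{DWY2} as a difficult problem.

We prove that the square-root law needs no geometric assumption and holds for
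all sets:
\begin{equation}\label{sqrt}
\sum_{y\in F}G(x,y)\leq C\,|F|^{1/2},\quad x\in X,\ F\subset X,
\end{equation}
see Theorem~\ref{greenthm}. In other words $G(x,\cdot)$ is in weak $\ell^2$, and
hence in $\ell^s$ for each $s>2$. Balls in a regular tree show that
(\ref{sqrt}) is sharp. From it we get a complete answer to the question above:
\emph{the exponents for which \textup{(\ref{HSM})} always holds are exactly
$q\geq4$}. Each $q<4$ fails already for the simple random walk on some Cayley
graph, see Theorems~\ref{hsmthm} and~\ref{sharpthm}.

By (\ref{sqrt}), a branching random walk with mean offspring at most $1/\rho$
visits any set $F$ at most $C|F|^{1/2}$ times on average. In particular
$\omega(1/\rho)\leq v/2$ on every finitely generated nonamenable group. We also
get $\sum_{y\in F}G(x,y)^2\leq C(1+\log|F|)$, which for balls is an averaged
form of the bound on spheres. On manifolds the method gives the analogue of
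(\ref{hyperbolic}) with $q=2^*$ in dimensions three and four
(Corollary~\ref{manifoldcor}). We do not decide that case in higher dimensions,
nor the bound on individual spheres, nor the continuity of $\omega$.

The decay of return probabilities does not explain these results. On a regular
tree $\rho^{-2n}p_{2n}(x,x)$ is of order $n^{-3/2}$, just as on $\Z^3$, where
(\ref{sqrt}) is false and the Sobolev inequality requires $q\geq6$. As in
\cite{GouezelLalley,Gouezel}, we turn the finiteness of the $\ell^2$ norm of the
Green function for $r<1/\rho$ into a bound which is uniform in $r$. Those papers
concatenate geodesics, whereas we cut paths at a level set of the Green function
itself. Our counterexample builds on Cartwright's observation \cite{Cartwright}
that an abelian free factor of rank at least five can govern the edge of the
spectrum.

\section{Proofs}

We treat graphs and manifolds together. Let $(X,m)$ be a $\sigma$-finite measure
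space, and let $p\geq0$ be a bounded symmetric measurable kernel with
$\int p(x,y)\,m(dy)=1$ for all $x$. We write $P$ for the corresponding operator
and $\rho$ for its norm on $L^2(m)$, and we define $G$ by (\ref{Green}). All
functions are real.

We call $p$ \emph{uniform} if there are $0<\kappa\leq1$ and a countable
partition of $X$ into measurable \emph{cells} $X_i$, with $\inf_im(X_i)>0$, such
that the following holds. If $x,x'$ lie in one cell, then
\begin{align}
p_{2n}(x,x')&\geq\kappa^2p_{2n}(y,y),\quad y\in X,\ n\geq1,\label{U1}\\
p_3(x,y)&\geq\kappa\,p(x',y),\quad y\in X.\label{U2}
\end{align}
Moreover, for each $n$ there is $N_n$ such that every cell $X_i$ admits a union
$U_i$ of at most $N_n$ cells with
\begin{equation}\label{U3}
\int_{U_i}p_n(x,y)\,m(dy)\geq\frac34,\quad x\in X_i.
\end{equation}
The kernels of Section~1 are uniform, with the counting measure and one-point
cells. Indeed, (\ref{U1}) and (\ref{U3}) follow from transitivity, and
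$p_3(x,y)\geq p_2(x,x)p(x,y)$.

\begin{lem}\label{levellem}
Let $0<r<1/\rho$, $T=rP$,
\[
g_x=\sum_{n\geq1}r^np_n(x,\cdot),\qquad b=\sup_x\|g_x\|_2 .
\]
Suppose that $\langle g_x,g_{x'}\rangle\geq\kappa^2b^2$ whenever $x,x'$ lie in
one cell. Fix $o\in X$ and $t>0$, and put $h=g_o$, $A=\{h>t\}$,
$E=\{h\leq\kappa t/2\}$. Then
\[
\sum_i\Big(\int_{X_i\cap E}T(h1_A)\,dm\Big)^2\leq\frac{4}{\kappa^2}.
\]
\end{lem}

\begin{proof}
Since $\|T\|<1$, $g_x=r(I-T)^{-1}p(x,\cdot)$ and
$\|p(x,\cdot)\|_2^2\leq\sup p$, we have $0<b<\infty$. In particular
$m(A)<\infty$ and $h1_A\in L^1$. Let $D=X\setminus A$ and
\[
S=\sum_{n\geq0}(1_DT1_D)^n,\qquad f=1_DT(h1_A),\qquad f_i=f1_{X_i\cap E}.
\]
The operator $S$ is symmetric and positivity preserving on $L^2(D)$. From
$Th\leq h$ we get $f+1_DT(h1_D)\leq h1_D$, and by iteration
\begin{equation}\label{Sf}
Sf\leq h1_D .
\end{equation}
Put $\sigma_i=1_ATSf_i$. By symmetry and (\ref{Sf}),
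\begin{equation}\label{sigma}
t\|\sigma_i\|_1\leq\langle h1_A,TSf_i\rangle=\langle Sf,f_i\rangle
\leq\langle h,f_i\rangle\leq\frac{\kappa t}{2}\|f_i\|_1 .
\end{equation}
The operator $K=T(I-T)^{-1}$ has the kernel $g_x(y)$. Applying it to the
identity $(I-T)Sf_i=f_i-\sigma_i$ gives
\[
TSf_i=Kf_i-K\sigma_i .
\]
As $f_i\geq0$ is supported in one cell, the assumption yields
$\|Kf_i\|_2\geq\kappa b\|f_i\|_1$. By Minkowski's inequality,
$\|K\sigma_i\|_2\leq b\|\sigma_i\|_1$. Together with (\ref{sigma}) this shows
that
\[
\|TSf_i\|_2\geq\frac{\kappa b}{2}\|f_i\|_1 .
\]
The functions $TSf_i$ are nonnegative, and their sum is at most
$TSf\leq Th\leq h$. Therefore
\[
\frac{\kappa^2b^2}{4}\sum_i\|f_i\|_1^2\leq\sum_i\|TSf_i\|_2^2
\leq\|h\|_2^2\leq b^2 .
\]
It remains to cancel $b^2$ and to note that $E\subset D$.
\end{proof}

\begin{thm}\label{greenthm}
Let $p$ be uniform and $\rho<1$. There is a constant $C$ such that for all
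$o\in X$ and all measurable $F\subset X$,
\[
\int_FG(o,y)\,m(dy)\leq C\,m(F)^{1/2}.
\]
\end{thm}

\begin{proof}
Fix an even $k$ with $\rho^{-k}>24/\kappa$, and let
$24/\kappa\leq r<\rho^{-k}$. We use Lemma~\ref{levellem}, and its notation, for
the kernel $p_k$. Its assumption follows from (\ref{U1}), because
\[
\langle g_x,g_{x'}\rangle=\sum_{n\geq2}(n-1)r^np_{kn}(x,x').
\]
The number $M=\sup_{s>0}s^2m(\{h>s\})$ is positive and finite, as $h\in L^2$.
We will bound it independently of $r$ and $o$. For $0\leq\varphi\leq1$ the layer
cake formula gives
\begin{equation}\label{cake}
\int\varphi h\,dm\leq\int_0^\infty\min(\|\varphi\|_1,Ms^{-2})\,ds
=2\big(M\|\varphi\|_1\big)^{1/2}.
\end{equation}
Choose $t$ so that $a=m(A)$ satisfies $t^2a\geq M/2$. Then
$\int_Ah\,dm\leq3ta$ by (\ref{cake}). For $w=P^k1_A$ we obtain
\[
\int wh\,dm=\int_AP^kh\,dm\leq\frac1r\int_Ah\,dm\leq\frac{\kappa ta}{8},
\]
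and hence
\begin{equation}\label{drop}
\int_{X\setminus E}w\,dm\leq\frac a4 .
\end{equation}

If $x,x'$ lie in one cell, then (\ref{U2}) gives
$p_{n+k}(x,o)\geq\kappa^{k/2}p_n(x',o)$ for $n\geq1$, so
$h(x)\geq\kappa^{k/2}h(x')$. The cells which meet $A$ are thus contained in
$\{h>\kappa^{k/2}t\}$, a set of measure at most $2\kappa^{-k}a$. By (\ref{U3})
there is a union $U$ of at most $C_1a$ cells with $\int_Uw\,dm\geq3a/4$, where
$C_1=2\kappa^{-k}N_k/\inf_im(X_i)$. By (\ref{drop}),
$\int_{U\cap E}w\,dm\geq a/2$. Since $T(h1_A)\geq tw$, the Cauchy--Schwarz
inequality and Lemma~\ref{levellem} give
\[
\Big(\frac{ta}{2}\Big)^2\leq C_1a\cdot\frac{4}{\kappa^2}.
\]
Consequently $M\leq2t^2a\leq32C_1/\kappa^2$.

Letting $r\uparrow\rho^{-k}$ in (\ref{cake}), we see that
$h_*=\sum_{n\geq1}\rho^{-kn}p_{kn}(o,\cdot)$ satisfies
$\int\varphi h_*\,dm\leq C_2\|\varphi\|_1^{1/2}$ for $0\leq\varphi\leq1$.
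Finally,
\[
G(o,\cdot)=\sum_{j=1}^{k-1}\rho^{-j}p_j(o,\cdot)
+\sum_{j=0}^{k-1}\rho^{-j}P^jh_* .
\]
The first sum is bounded in $L^2$, uniformly in $o$. For the second we take
$\varphi=P^j1_F$, which has values in $[0,1]$ and integral $m(F)$.
\end{proof}

\begin{cor}\label{smoothcor}
Let $p$ be uniform and $\rho<1$. There is a constant $C$ such that
\[
\|Pu\|_4^2\leq C\,\langle u,(\rho-P)u\rangle,\quad u\in L^2(m).
\]
\end{cor}

\begin{proof}
We begin with the usual layer cake argument for the weak Young inequality,
compare \cite[Section 4.3]{LiebLoss}. Let $f\in L^2$ with $\|f\|_{4/3}=1$, and
let $a(s)=m(\{|f|>s\})$, so that $a(s)\leq s^{-4/3}$. By
Theorem~\ref{greenthm},
\begin{align*}
\iint G(x,y)|f(x)f(y)|\,m(dx)\,m(dy)
&\leq2C\int_0^\infty a(t)\int_0^ta(s)^{1/2}\,ds\,dt\\
&\leq6C\int_0^\infty a(t)\,t^{1/3}\,dt=\frac{9C}{2}.
\end{align*}
For $0<r<1/\rho$ and $T=rP$, the operator $I-T$ is positive and invertible, and
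the kernel of $T^2(I-T)^{-1}$ lies between $0$ and $G$. Hence
\[
\langle Tu,f\rangle^2\leq\langle u,(I-T)u\rangle\,
\langle f,T^2(I-T)^{-1}f\rangle\leq\frac{9C}{2}\langle u,(I-T)u\rangle .
\]
We take the supremum over $f$ and let $r\uparrow1/\rho$.
\end{proof}

\begin{thm}\label{hsmthm}
Let $p$ be a symmetric Markov kernel on a countable set, invariant under a
transitive group, with $\rho<1$. Then \textup{(\ref{sqrt})} holds, and
\textup{(\ref{HSM})} holds for every $q\geq4$.
\end{thm}

\begin{proof}
The first claim is contained in Theorem~\ref{greenthm}. Let
$Q=\mathcal{E}(u)-\lambda\|u\|_2^2=\langle u,(\rho-P)u\rangle$. As
$0\leq\rho-P\leq2$, we have $\|(\rho-P)u\|_2^2\leq2Q$. By
Corollary~\ref{smoothcor},
\[
\rho\|u\|_q\leq\|Pu\|_4+\|(\rho-P)u\|_2\leq C\,Q^{1/2}.\qedhere
\]
\end{proof}

\begin{cor}\label{manifoldcor}
Let $X$ be a connected normal Riemannian covering of a closed manifold of
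dimension $n\in\{3,4\}$, with nonamenable deck group. Let $\lambda$ be the
bottom of the spectrum of $-\Delta$ on $X$. For $4\leq q\leq2^*$ there is $c>0$
such that
\[
\int_X|\nabla u|^2\geq\lambda\|u\|_2^2+c\|u\|_q^2,\quad u\in C_c^\infty(X).
\]
\end{cor}

\begin{proof}
Let $p_t$ be the heat kernel and $p=p_1$. By cocompactness $p$ is bounded and
the Ricci curvature is bounded below, so $p$ is Markov. We have
$\rho=e^{-\lambda}$, and $\lambda>0$ by Brooks' theorem \cite{Brooks}. As cells
we take the translates of a bounded Borel fundamental domain. The Li--Yau
Harnack inequality \cite[Theorem 2.2]{LiYau} gives a constant $C$ such that
\[
p_s(x',y)\leq Cp_{s+1/2}(x,y),\quad s\geq1,\ y\in X,
\]
whenever $x,x'$ lie in one cell. Four applications give (\ref{U2}). In
(\ref{U1}) we may assume by invariance that $y$ lies in the cell of $x$ and
$x'$, and then $p_{2j}(y,y)\leq p_{2j-1}(y,y)\leq C^2p_{2j}(x,x')$. Condition
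(\ref{U3}) follows from invariance and Dini's theorem on the closure of one
cell. Thus $p$ is uniform.

Let $\mathcal{H}=-\Delta-\lambda$ and $Q=\langle u,\mathcal{H}u\rangle$, and
note that $e^{-\mathcal{H}}=P/\rho$. Since $1-e^{-s}\leq s$,
Corollary~\ref{smoothcor} yields $\|e^{-\mathcal{H}}u\|_4^2\leq CQ$. The
operator $P$ maps $L^4$ boundedly into $L^4\cap L^\infty$, so
$\|e^{-2\mathcal{H}}u\|_q^2\leq CQ$. For $s\geq0$ we have
$(1+\lambda+s)(1-e^{-2s})^2\leq(3+2\lambda)s$, and the spectral theorem gives
\[
\|u-e^{-2\mathcal{H}}u\|_{W^{1,2}}^2\leq(3+2\lambda)Q .
\]
We conclude by the embedding $W^{1,2}(X)\subset L^q(X)$, $2\leq q\leq2^*$, which
is obtained by summing the local Sobolev inequality over the deck group.
\end{proof}

We turn to the optimality of the exponent. The idea is to attach to $\Z^4$ a
locally finite group along which the walk moves very slowly, so that the
effective dimension is only slightly above four.

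Let $L$ be the direct sum of groups of order two with generators
$a_0,a_1,\ldots$, let $H=\Z^4\times L$, and consider the HNN extension
\[
\Gamma=\big\langle H,s_0,s_1\ \big|\ s_ia_js_i^{-1}=a_{j+1}
\text{ for }j\equiv i\ (\mathrm{mod}\ 2)\big\rangle .
\]
Killing $H$ maps $\Gamma$ onto the free group on $s_0,s_1$, so $\Gamma$ is
nonamenable. Put $\mathcal{T}=\{s_0^{\pm1},s_1^{\pm1}\}$ and
$L_\tau=H\cap\tau H\tau^{-1}$ for $\tau\in\mathcal{T}$. We use the following
standard facts \cite[Chapter I]{Serre}. The group $H$ embeds in $\Gamma$.
Joining $xH$ to $x\tau H$, for $x\in\Gamma$ and $\tau\in\mathcal{T}$, makes
$\Gamma/H$ a tree. The groups $L_\tau$ are the associated subgroups of the
extension. Thus each $L_\tau$ is generated by elements $a_j$ whose indices have
one parity, and conjugation by $\tau$ maps $L_{\tau^{-1}}$ onto $L_\tau$,
shifting all indices by $1$ or all by $-1$.

For $N\geq1$ let $Z_N=(\Z^4\cap[-N,N]^4)\setminus\{0\}$, $\eps=1/|Z_N|$ and
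$\nu=\eps1_{Z_N}$. We consider the simple random walk on the Cayley graph of
$\Gamma$ with the generating set $Z_N\cup\{a_0\}\cup\mathcal{T}$. Let
$W=(1+5\eps)P$, which is $\eps$ times the adjacency operator, and let
$\Lambda=\|W\|\leq2$. The edges between $H$ and $\tau H$ are exactly
$(y,y\tau)$ with $y\in L_\tau$.

An \emph{excursion} is a path with $n\geq1$ edges whose endpoints lie in $H$ and
whose other vertices do not. For $z>0$ we give it the weight $\eps^nz^{1-n}$.
Let $\mu_z(y)$ be the total weight of the excursions from $e$ to $y$. By the
tree structure,
\begin{equation}\label{mu}
\mu_z=\nu+\eps\delta_{a_0}+\sum_{\tau\in\mathcal{T}}\Sigma_{z,\tau},
\end{equation}
where $\Sigma_{z,\tau}$ counts the excursions with first step $\tau$ and is
supported on $L_\tau$. Every element of $L$ is its own inverse, so $\mu_z$ is
symmetric. For a measure $\mu$ on $H$ put
$\gamma(z,\mu)=\sum_{n\geq0}z^{-n-1}\mu^{*n}$. Splitting paths into excursions
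gives
\begin{equation}\label{trace}
\sum_{n\geq0}z^{-n-1}W^n(e,y)=\gamma(z,\mu_z)(y),\quad y\in H.
\end{equation}

\begin{lem}\label{examplelem}
Let $\mu=\mu_\Lambda$, and let $m_j$ be the $\mu$-measure of the set of elements
of $H$ in which $a_j$ occurs. There are numbers $\theta=\theta(N)>0$, tending to
$0$ as $N\to\infty$, such that for all large $N$
\[
\mu(H)=\Lambda\qquad\text{and}\qquad m_j\leq2\theta^j,\quad j\geq0.
\]
\end{lem}

\begin{proof}
For $z>\Lambda$, convolution with (\ref{trace}) is the compression of
$(z-W)^{-1}$ to $\ell^2(H)$, so it is bounded. On an abelian group the norm of a
convolution with a nonnegative kernel equals the sum of the kernel. Hence
$\mu_z(H)<z$, and monotone convergence gives $\mu(H)\leq\Lambda$.

\emph{Step 1.} Let $\mu'\geq\mu$ be a symmetric measure on $H$ with
$\mu'(H)\leq z$, and let $\gamma'=\gamma(z,\mu')$. We claim that, with an
absolute constant $C_0$,
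\begin{equation}\label{bubble}
(\gamma'*\gamma')(xL_\tau)\leq B:=C_0\log(1/\eps),\quad x\in H,\
\tau\in\mathcal{T}.
\end{equation}
By monotone convergence we may assume that $\mu'(H)<z$.

We have $a_j=w_ja_0w_j^{-1}$, where $w_j$ is a positive word of length $j$ in
$s_0,s_1$. This expression spells an excursion, so
$\mu(a_j)\geq(\eps/2)^{2j+1}$. For $\xi\in[-\pi,\pi]^4$,
\[
1-\widehat\nu(\xi)=(1+\eps)\Big(1-\prod_{i=1}^4D(\xi_i)\Big),\qquad
D(s)=\frac{1}{2N+1}\sum_{|k|\leq N}e^{iks}.
\]
Pairing consecutive terms shows that $|D(s)|\leq\frac13+\frac23\cos(s/2)$ for
$|s|\leq\pi$. Thus $1-\widehat\nu(\xi)\geq c|\xi|^2$ with an absolute $c>0$.

Let $\chi$ be a Haar distributed character of $L/L_\tau$, and let $J$ be the
first index with $\chi(a_J)=-1$. For $j$ of one of the two parities the values
$\chi(a_j)$ are independent uniform signs, so $\mathbf{E}J\leq3$. Moreover,
\[
z-\widehat{\mu'}(\xi,\chi)\geq\mu'(H)-\widehat{\mu'}(\xi,\chi)
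\geq c|\xi|^2+(\eps/2)^{2J+1}.
\]
By Fourier inversion on $H/L_\tau$, the left side of (\ref{bubble}) is at most
\[
\mathbf{E}\int_{[-\pi,\pi]^4}
\frac{d\xi}{\big(c|\xi|^2+(\eps/2)^{2J+1}\big)^2}
\leq C\,\mathbf{E}(2J+1)\log(2/\eps).
\]
This proves (\ref{bubble}). We put $\theta=4\eps^2B$ and take $N$ so large that
$\theta\leq1/2$.

\emph{Step 2.} We write an equation for $\Sigma_z=(\Sigma_{z,\tau})_\tau$. Given
any family $\Sigma=(\Sigma_\tau)_\tau$ of measures on the groups $L_\tau$,
define $\mu[\Sigma]$ as in (\ref{mu}). Expand $\gamma(z,\mu[\Sigma])(y)$ as a sum
over walks in $H$ from $e$ to $y$, each step being labelled by one of the six
summands of $\mu[\Sigma]$. Let $\gamma_\tau(y)$ be the sum over those walks in
which no step labelled $\Sigma_{\tau^{-1}}$ starts in $L_{\tau^{-1}}$, and put
\[
\Phi_z(\Sigma)_\tau(\tau y\tau^{-1})=\eps^2\gamma_\tau(y),
\quad y\in L_{\tau^{-1}}.
\]
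Each term of these sums is nondecreasing in $\Sigma$ and in $1/z$.

Take an excursion from $e$ with first step $\tau$, remove its first and last
edges, and translate it by $\tau^{-1}$. The result is an arbitrary path from $e$
to $L_{\tau^{-1}}$ which uses no edge between $H$ and $\tau^{-1}H$. By
induction, $\Phi_z^n(0)_\tau$ counts the excursions with first step $\tau$ which
stay within distance $n$ of $H$ in the tree. Therefore
\begin{equation}\label{fixed}
\Sigma_z=\lim_{n\to\infty}\Phi_z^n(0)=\Phi_z(\Sigma_z).
\end{equation}
From now on $\Sigma=\Sigma_\Lambda$ and $\gamma=\gamma(\Lambda,\mu)$.

\emph{Step 3.} Suppose that $\mu(H)=\Lambda-3\eta$ with $\eta>0$, and let
$z=\Lambda-\eta$. Let $\mathcal{S}$ be the set of families $\Sigma'\geq\Sigma$
for which the total mass of $\Sigma'-\Sigma$ is at most $\eta$. For
$\Sigma'\in\mathcal{S}$ put $\mu'=\mu[\Sigma']$ and $\gamma'=\gamma(z,\mu')$.
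Then $\mu'(H)<z$, and by the resolvent identity
\[
0\leq\gamma'-\gamma=(\eta\delta_e+\mu'-\mu)*\gamma'*\gamma
\leq(\eta\delta_e+\mu'-\mu)*\gamma'*\gamma'.
\]
By (\ref{bubble}), $\gamma'-\gamma$ has mass at most $2\eta B$ on each $L_\tau$.
When $(\Lambda,\Sigma)$ is replaced by $(z,\Sigma')$, the partial sum
$\gamma_\tau$ increases by no more than the full sum $\gamma$. Hence
$\Phi_z(\Sigma')-\Sigma=\Phi_z(\Sigma')-\Phi_\Lambda(\Sigma)$ is nonnegative and
has total mass at most $4\eps^2\cdot2\eta B\leq\eta$.

So $\Phi_z$ maps $\mathcal{S}$ into itself. As
$\Phi_z^n(0)\leq\Phi_z^n(\Sigma)$, it follows from (\ref{fixed}) that
$\mu_z(H)<z$. Then (\ref{trace}) converges at $y=e$. This is impossible, since
$z<\Lambda=\limsup_nW^n(e,e)^{1/n}$. Thus $\mu(H)=\Lambda$.

\emph{Step 4.} Let $\mu^{(i)}$ be the restriction of $\mu$ to the elements in
which $a_i$ occurs. If $a_i$ occurs in a product, it occurs in one of the
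factors. So on these elements $\gamma\leq\gamma*\mu^{(i)}*\gamma$, and by
(\ref{bubble}) the latter measure has mass at most $Bm_i$ on each $L_\tau$. By
(\ref{fixed}), $\Sigma_\tau(\tau y\tau^{-1})\leq\eps^2\gamma(y)$ for
$y\in L_{\tau^{-1}}$. Since conjugation shifts the indices by $\pm1$,
(\ref{mu}) gives
\[
m_j\leq\theta\max(m_{j-1},m_{j+1}),\quad j\geq1.
\]
Hence $\sup_{i\geq j}m_i\leq\theta\sup_{i\geq j-1}m_i$. As $m_i\leq\Lambda\leq2$
for all $i$, the lemma follows.
\end{proof}

\begin{thm}\label{sharpthm}
For every $q<4$ there is a Cayley graph of the finitely generated nonamenable
group $\Gamma$ on which the simple random walk satisfies \textup{(\ref{HSM})}
with no $c>0$.
\end{thm}

\begin{proof}
We may assume that $q\geq2$. Fix $N$ so large that Lemma~\ref{examplelem}
applies, $\theta\leq1/2$ and $\theta^{4/q-1}<1/2$. Suppose that (\ref{HSM})
holds, that is,
\[
\langle u,(\Lambda-W)u\rangle\geq c\|u\|_q^2,\quad u\in\ell^2(\Gamma).
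\]
Let $\varphi$ be a finitely supported function on $H$. For $z>\Lambda$ extend
$f=z\varphi-\mu_z*\varphi$ by zero to $\Gamma$, and let $u=(z-W)^{-1}f$. By
(\ref{trace}), $u=\varphi$ on $H$, so
\[
c\|\varphi\|_q^2\leq\langle u,(z-W)u\rangle
=\langle\varphi,z\varphi-\mu_z*\varphi\rangle .
\]
Letting $z\downarrow\Lambda$ and using $\mu(H)=\Lambda$, we obtain
\begin{equation}\label{SobolevH}
c\|\varphi\|_q^2\leq\frac12\sum_{x,y\in H}\mu(y)
\big(\varphi(xy)-\varphi(x)\big)^2 .
\end{equation}

For $j\geq1$ let $R=\theta^{-j/2}$, let $L^j$ be the subgroup generated by
$a_0,\ldots,a_{j-1}$, and take
\[
\varphi(x,l)=(R-|x|_\infty)_+\,1_{L^j}(l),\quad (x,l)\in\Z^4\times L.
\]
Below, the constants do not depend on $j$. The terms with $y\in Z_N$ contribute
at most $CR^42^j$ to the right side of (\ref{SobolevH}). Those with $y\in L^j$
vanish. Those with $y\in L\setminus L^j$ contribute at most
\[
\|\varphi\|_2^2\sum_{i\geq j}m_i\leq CR^62^j\theta^j=CR^42^j .
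\]
On the other hand, $\|\varphi\|_q^2\geq c'R^{2+8/q}$. Hence (\ref{SobolevH})
implies that
\[
\theta^{-j(4/q-1)}=R^{8/q-2}\leq C\,2^j,\quad j\geq1,
\]
which contradicts the choice of $N$.
\end{proof}

\end{document}
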